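\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathcal E}
\newcommand{\Bad}{\mathcal B}
\newcommand{\eps}{\epsilon}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Iterated blowups of geodesics]{The number of blowups needed to straighten a sub-Riemannian geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

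\begin{abstract}
Hakavuori and Le Donne proved that $s$ successive blowups turn any geodesic of a sub-Riemannian manifold of step $s$ into a line. We show that the optimal number is $(1+o(1))\log_2 s$. For the upper bound, we prove that one blowup halves the step. For the lower bound, we construct geodesics in Carnot groups of step $O(\nu2^\nu)$ with a $\nu$ times iterated tangent that is not a line. In particular, geodesics in sub-Riemannian Carnot groups need not be differentiable.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The regularity problem in sub-Riemannian geometry asks how singular a geodesic, meaning an isometric embedding of an interval, can be. It is now known that geodesics need not be smooth \cite{CJM,RSS}, and that in Carnot groups their velocities can have arbitrarily small H\"older exponents \cite{CLNa,CLNb}.

One way to measure a singularity is to count the blowups needed to remove it. Let $N(s)$ be the least $\nu\ge1$ such that, in all sub-Riemannian manifolds of step at most $s$, all $\nu$ times iterated tangents of geodesics are lines. If all geodesics were differentiable, $N(s)$ would be $1$. We determine its actual asymptotics.

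\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $s\ge3$
\[ \log_2s-\log_2\log_2s-C\le N(s)\le\lfloor\log_2(2s/3)\rfloor. \]
The lower bound holds already among Carnot groups.
\end{theorem}

Building on the exclusion of corners \cite{LM,HL16} and the existence of one tangent line \cite{MPVa}, Hakavuori and Le Donne proved $N(s)\le s$ in \cite[Theorem 1.1]{HL23}, and observed that $s-1$ suffices. Le Donne and Lokutsievskiy \cite{LL} recently proved that geodesics are $C^{1,1/8}$ in step at most $5$, and in Carnot groups of step at most $6$. This gives $N(s)=1$ for $s\le5$ and lowers the general bound by a constant. In the other direction, as reported in \cite{LL}, Wang and Zelenko \cite{WZ} found a geodesic with discontinuous velocity in a smooth structure. A non-differentiable geodesic in a structure of step $7$ is announced in \cite[Section 1.3]{LL}. We know of no earlier sublinear upper bound or unbounded lower bound for $N(s)$, and of no earlier failure of $C^1$ regularity in a sub-Riemannian Carnot group.

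It is convenient to describe tangents through controls. Locally a sub-Riemannian structure is a linear map $w\mapsto X_w$ from a Euclidean space $V$ to smooth vector fields. The rank may vary. The curve driven by a control $u$ solves $\dot\gamma=X_u(\gamma)$, and the length of $u$ is $\int|u|$. A geodesic has a control with $|u|=1$. A \emph{blowup} of $u$ at an interior time $\bar t$ is a weak $L^2_{\rm loc}(\R)$ limit of $u(\bar t+h_j\,\cdot)$ with $h_j\downarrow0$. The tangents of $\gamma$ at $\bar t$ are the curves through the origin of the nilpotent approximation that are driven by these blowups, see \cite{MPVb}. As in \cite{HL23}, all further blowups are taken at time $0$. A \emph{line} is a curve driven by a constant control.

Let $\F_s(V)$ be the free Carnot group of step $s$ over $V$, with layers $V_1=V,V_2,\dots,V_s$. We call $u:\R\to V$ \emph{$s$-minimal} if it drives a geodesic $\R\to\F_s(V)$.

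\subsection{Statement of the results}
By \cite{HL23}, blowing up a Carnot geodesic lowers by one the step needed for its minimality. In fact the step is halved, and this is true in manifolds too.

\begin{theorem}[Blowups halve the step]\label{thm:half}
In a sub-Riemannian manifold of step at most $s$, with $s\ge2$, every blowup of the control of a geodesic is $\lfloor s/2\rfloor$-minimal.
\end{theorem}

Most of the paper is spent showing that the factor $2$ is optimal.

\begin{theorem}[Persistent singularities]\label{thm:examples}
There is an absolute constant $C$ with the following property. For each $\nu\ge1$ there are a sub-Riemannian Carnot group $G$ of step at most $C\nu2^\nu$ and a geodesic $\gamma:\R\to G$ that has a $\nu$ times iterated tangent at $0$ which is not a line.
\end{theorem}

At a point of differentiability all blowups of the control are constant. So the case $\nu=1$ has the following consequence.

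\begin{corollary}
Some sub-Riemannian Carnot group contains a geodesic $\gamma:\R\to G$ that is not differentiable at $0$. In particular, geodesics of real-analytic structures need not be $C^1$.
\end{corollary}

The constant $C$ and the ranks of the examples are very large. We do not know whether the term $\log_2\log_2s$ in Theorem~\ref{thm:main} is needed.

Theorem~\ref{thm:half} is proved by the cut and correct method of \cite{LM,HL16,MPVa,HL23}, with all layers corrected at once. Corrections of this kind, based on the spaces $W_j$ of Section~\ref{sec:up}, are used in \cite{LL}. In Theorem~\ref{thm:examples} we confine competitors by integrals of squares, an idea going back to Liu and Sussmann \cite{LS} and used in \cite{CJM}. Chains of primitives, the peak estimate \eqref{eq:peak} and approximate calibrations appear in \cite{CLNa,CLNb}. Polynomial differential equations were encoded in abnormal curves in \cite{Hak}. The new point is an inductive construction that makes a given infinite geodesic reappear as a tangent.

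\subsection{Organization of the paper}
Section~\ref{sec:prelim} introduces two tools for the examples: models, which certify minimality, and rigid tuples, which are functions determined by finitely many integrals. Section~\ref{sec:up} is independent of it and proves Theorem~\ref{thm:half} and the upper bound. Section~\ref{sec:sharp} proves Theorem~\ref{thm:examples} and the lower bound.

\section{Preliminaries: models and rigid tuples}\label{sec:prelim}

We write $\lesssim$ for an inequality up to a constant factor. The \emph{signature of order $s$} of a control on a compact interval is the endpoint of the curve it drives from the identity of $\F_s(V)$. It carries the same information as the iterated integrals of the control up to order $s$.

\subsection{Systems and models}
\begin{definition}
A \emph{system} on $V$ consists of finitely many real variables $z_i$, with integer \emph{degrees} $d_i\ge1$ and \emph{orders} $e_i\in\{0,\dots,d_i\}$, and equations
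\[ \dot z_i=\ip{P_i(z)}{u}. \]
Here $P_i$ is a $V$-valued polynomial whose monomials have degree $d_i-1$ and order at least $e_i-1$. The degree and order of a monomial are the sums of those of its factors. The \emph{defect} of $z_i$ is $d_i-e_i$.
\end{definition}

Trajectories start at $z=0$ unless otherwise stated. A \emph{loop} is a control whose trajectory ends at $0$. We set $\|z\|=\max|z_i|^{1/d_i}$. The \emph{$r$-dilate} $u(\cdot/r)$ of a control multiplies length by $r$ and $z_i$ by $r^{d_i}$.

\begin{lemma}\label{lem:ballbox}
Suppose all degrees are at most $d$. The final state of a trajectory depends only on its initial state and on the signature of order $d$ of the control. Every state $z$ reachable from $0$ is reached by a control of length $\lesssim\|z\|$.
\end{lemma}
\begin{proof}
The vector of all monomials of degree at most $d$ obeys a linear equation whose matrices lower the degree by one. This defines a unipotent action of $\F_d(V)$ and proves the first claim. By the Chevalley--Rosenlicht theorem \cite[Theorem 3.1.4]{CG}, orbits of unipotent actions are closed submanifolds. Hence the reachable states with $\|z\|=1$ form a compact subset of the orbit of $0$, and are reached by controls of bounded length. Dilation gives the second claim.
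\end{proof}

Let $p$ be an absolute constant, to be fixed in \eqref{eq:constants}.

\begin{definition}
A \emph{model} consists of the following data:
\begin{itemize}
\item a system $z$ on $V$, and a unit vector $Y$ such that the constant control $Y$ fixes $z=0$;
\item finitely many \emph{masses} $\mu_\alpha=\int\ip{Q_\alpha(z)}{u}\,dt$ of degrees $q_\alpha\in[2,p]$, where $Q_\alpha$ is homogeneous of degree $q_\alpha-1$;
\item a control $\bar u:\R\to V$ with $|\bar u|=1$, and $\bar u=Y$ outside $[0,1]$.
\end{itemize}
Define the \emph{excess} by $\ex(u)=\int(|u|-\ip uY)\,dt$. We require:
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $\bar u$ is a loop, along which the variables of positive order vanish identically;
\item\label{M2} every loop with the same final masses $\bar\mu_\alpha$ as $\bar u$ has excess at least $\ex(\bar u)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:model}
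In a model whose variables and masses have degree at most $d$, the control $\bar u$ is $d$-minimal. Moreover, if a trajectory satisfies, for some $t_1<t_2$ and $r,\eps>0$,
\[ \|z(t_1)\|,\|z(t_2)\|\le\eps,\qquad|\mu_\alpha(t_2)-\mu_\alpha(t_1)-r^{q_\alpha}\bar\mu_\alpha|\le\eps^{q_\alpha}\quad\text{for all }\alpha, \]
then $\ex(u|_{[t_1,t_2]})\ge r\ex(\bar u)-C\eps$, where $C$ depends only on the model.
\end{lemma}
\begin{proof}
For $T\ge1$, a control with the same signature as $\bar u|_{[-T,T]}$ is a loop with the same masses and the same $\int\ip uY$. By \ref{M2} it is not shorter.

For the second claim, use Lemma~\ref{lem:ballbox} to complete $u|_{[t_1,t_2]}$ to a loop, adding length $O(\eps)$. Its masses differ by $O(\eps^{q_\alpha})$ from those of the $r$-dilate of $\bar u$. The mass vectors of loops form a group. So by Lemma~\ref{lem:ballbox} for the system $(z,\mu)$, a further loop of length $O(\eps)$ removes the difference. The excess has grown by $O(\eps)$, and \ref{M2} applies after dilation.
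\end{proof}

\subsection{Rigid tuples}
For functions on $\R$ put $\|\cdot\|_*=\|\cdot\|_2+\|\cdot\|_\infty$. Functions with bounded Lipschitz constant satisfy $\|a\|_\infty\lesssim\|a\|_2^{2/3}$. The \emph{moments} of a finite tuple $a$ of functions in $H^1(\R)$ are the integrals of all products of two, three or four entries of $(a,a')$, repetitions allowed.

\begin{definition}
A finite tuple $f$ of compactly supported $C^1$ functions is \emph{$\kappa$-rigid} if for each $L$ there is $C$ with the following property. Suppose $a\in H^1$, $|a|,|a'|\le L$, and the moments of $a$ and $f$ differ by at most $\delta\in(0,1]$. Then $\|a(\cdot+y_0)-f\|_*\le C\delta^\kappa$ for some $y_0\in\R$.
\end{definition}

In this situation $a$ is bounded in $L^2$, and we have two basic estimates. First, if $P$ is a polynomial of ordinary degree at most two with $P(f,f')\equiv0$, then
\begin{equation}\label{eq:relation}
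\|P(a,a')\|_2\lesssim\delta^{1/2}.
\end{equation}
Second, since $\int a_i^2$ is a moment,
\begin{equation}\label{eq:weak}
\|a_i-f_i\|_2^2\le\delta+2\Big|\int(a_i-f_i)f_i\Big|.
\end{equation}

Fix an odd $M\ge5$ and put
\[ B(y)=(y(1-y))^M=\sum_ic_iy^i,\qquad b=B_+. \]
Thus $b$ is supported in $[0,1]$. It is essential that the exponents in the next two lemmas do not depend on $M$. In both proofs we may assume that $\delta$ is small.

\begin{lemma}\label{lem:base}
For $I\ge2M$ the tuple $(y^ib)_{0\le i\le I}$ is $\frac1{30}$-rigid.
\end{lemma}
\begin{proof}
By \eqref{eq:relation}, $a_0a_1'-a_0'a_1-a_0^2$ is $O(\delta^{1/2})$ in $L^2$. Likewise the Lipschitz functions $a_0a_{i+1}-a_1a_i$ and $a_0^2-\sum c_ia_i$ are uniformly $O(\delta^{1/3})$. Comparing $\int a_0^3$ with $\int a_0^2$ gives a point $y_*$ with $a_0(y_*)\gtrsim1$. Translate so that $y_*=(a_1/a_0)(y_*)$, which is a bounded number.

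Let $J$ be the component of $y_*$ in $\{a_0>\delta^{1/10}\}\cap(y_*-2,y_*+2)$. On $J$ the three relations give in turn
\[ a_1/a_0=y+O(\delta^{3/10}),\qquad a_i/a_0=y^i+O(\delta^{2/15}),\qquad a_0=B+O(\delta^{2/15}). \]
Hence $B>0$ on $J$, so $J\subset(0,1)$ and $a_0=\delta^{1/10}$ at both ends of $J$. As $b$ is unimodal and $b(y_*)\gtrsim1$, we get $b\le2\delta^{1/10}$ outside $J$. Now \eqref{eq:weak} gives $\|a_i-y^ib\|_2\lesssim\delta^{1/20}$.
\end{proof}

\begin{lemma}\label{lem:ops}
Let $f$ be $\kappa$-rigid, with $\kappa\le\frac12$, and contain $b$. Let $\mathcal F$ be its linear span. Adjoin finitely many $C^1$ functions $g$ supported in $[0,1]$, by one of the following rules. Then the enlarged tuple is $\kappa/15$-rigid.
\begin{enumerate}[label=(\alph*)]
\item Each $g$ is a linear combination of earlier entries or a product of two of them. Earlier entries may be new ones.
\item $gf_1=f_2f_3$ and $g^2\lesssim|f_1|$, where $f_1,f_2,f_3\in\mathcal F$.
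\item $g=F_+$, where $F\in\mathcal F$.
\item The new functions are the components of $b\theta$, where $\theta'=H\theta$ on $(0,1)$ and the entries of $bH$ lie in $\mathcal F$. Here $H$ and a fundamental matrix $\Phi$ satisfy $|H|,|\Phi^{\pm1}|\lesssim1/y$, and $\int b^2\Phi$ is invertible.
\end{enumerate}
\end{lemma}
\begin{proof}
Mark the entries of the competing tuple, and their linear combinations, with tildes. After translation, $\|\tilde f-f\|_*\lesssim\eps:=\delta^\kappa$. It suffices to prove $\|\tilde g-g\|_2\lesssim\eps^{1/10}$.

(a) By induction and \eqref{eq:relation}, $\|\tilde g-g\|_2\lesssim\eps$.

(b) By \eqref{eq:relation}, $\|(\tilde g-g)f_1\|_2\lesssim\eps$, so $\int g^2|\tilde g-g|\lesssim\eps$. By Cauchy--Schwarz $\int|g||\tilde g-g|\lesssim\eps^{1/2}$, and \eqref{eq:weak} applies.

(c) Pointwise,
\[ g(\tilde g-g)^2\le g^3-\tilde g^2F+2g|\tilde g(\tilde g-F)|. \]
The moment $\int\tilde g^2\tilde F$ shows that $\int(g^3-\tilde g^2F)=O(\eps)$. The relation $g(g-F)=0$ bounds the integral of the last term by $O(\eps)$. Again $\int|g||\tilde g-g|\lesssim\eps^{1/2}$.

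(d) The vector $g=b\theta$ satisfies $bg'-b'g=(bH)g$. On $J=\{b\ge\eps^{1/5}\}$ put $\tilde\theta=\tilde g/\tilde b$. By \eqref{eq:relation},
\[ \tilde\theta'-H\tilde\theta=\tilde b^{-2}\big(e+O(\eps/y)\big),\qquad\|e\|_2\lesssim\eps. \]
Since $y^{-2}\le1/b$, the derivative of $\Phi^{-1}(\tilde\theta-\theta)$ is $O(\eps^{2/5})$ in $L^1(J)$. Hence $\tilde g-g=b\Phi c+O(\eps^{2/5})$ on $J$ for a constant vector $c$. The moments $\int\tilde g\tilde b$ give $\int(\tilde g-g)b=O(\eps)$. Thus $(\int_Jb^2\Phi)c=O(\eps^{1/5})$, and $|c|\lesssim\eps^{1/5}$. Also $\int_{\R\setminus J}|g|\lesssim\eps^{1/5}$, because $|g|\lesssim b/y$. We conclude by \eqref{eq:weak}.
\end{proof}

\section{Blowups of geodesics}\label{sec:up}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Put $s'=\lfloor s/2\rfloor$. Let $\gamma:[-T,T]\to\R^m$ be a geodesic in a chart, with control $u$, and let $v=\lim u(h\,\cdot)$ along a sequence $h\to0$. Extend $w\mapsto X_w$ to $V_1\oplus\dots\oplus V_s$ by taking brackets. By iterating the fundamental theorem of calculus, the endpoint of a control of length $O(h)$ is given by its iterated integrals up to order $s$, with an error $O(h^{s+1})$. So for controls of length $O(h)$, locally uniformly in the initial point $x$:
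\begin{enumerate}[label=(\roman*)]
\item controls with the same signature of order $s$ have endpoints that differ by $O(h^{s+1})$;
\item a control with signature $\exp Z$ ends at $x+X_Z(x)+O(|Z|^2+h^{s+1})$.
\end{enumerate}

Let $L_t$ be the differential at $\gamma(t)$ of the flow of $X_u$ from time $t$ to time $T$. Define
\[ W_j=\Span\{L_tX_Y(\gamma(t)):Y\in V_j,\ 0<|t|<T\}. \]
Let $U\subset V$ be the span of all limits of $u(t)$ along sequences of Lebesgue points $t\to0$. Then $v$ takes values in $U$. For $Y\in V_{j-1}$ and a Lebesgue point $t$,
\[ L_tX_{[u(t),Y]}(\gamma(t))=\frac d{dt}L_tX_Y(\gamma(t))\in W_{j-1}. \]
Letting $t\to0$ we obtain
\begin{equation}\label{eq:lowering}
L_0X_Z(\gamma(0))\in W_{j-1}\qquad\text{for }Z\in[U,V_{j-1}],\ 2\le j\le s.
\end{equation}

Suppose $v$ is not $s'$-minimal. Since $|v|\le1$, for some $a>0$ there is a control of length less than $2a$ with the same signature of order $s'$ as $v|_{[-a,a]}$. After orthogonal projection we may assume that it takes values in $U$. Let $\sigma$ and $\Gamma$ be the curves in $\F_s(V)$ driven by $v$ and $u$, with $\sigma(0)=\Gamma(0)=1$. The signature of order $s$ of the shorter control is then $\sigma(-a)^{-1}z\sigma(a)$, where
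\[ z=\exp\sum_{j>s'}Z_j,\qquad Z_j\in[U,V_{j-1}]. \]
Write $\delta_h$ for the dilations. As $\delta_{1/h}\Gamma(\pm ha)\to\sigma(\pm a)$, there is $c>0$ such that for all small $h$ in the sequence some control $w_h$ of length at most $(2a-c)h$ has signature $\Gamma(-ha)^{-1}\delta_h(z)\Gamma(ha)$.

By \eqref{eq:lowering} there are finitely many $t_i\neq0$ and $Y_{ij}\in V_{j-1}$, independent of $h$, such that
\begin{equation}\label{eq:cancel}
L_0X_{Z_j}(\gamma(0))+\sum_iL_{t_i}X_{Y_{ij}}(\gamma(t_i))=0\qquad\text{for }s'<j\le s.
\end{equation}
Replace $u|_{[-ha,ha]}$ by $w_h$. At each time $t_i$ insert shortest controls with signatures $\exp(h^jY_{ij})$. These have length $O(h^{j/(j-1)})=o(h)$.

By (i), up to an error $O(h^{s+1})$, the replacement has the same effect as inserting at time $0$ a control of length $O(h)$ with signature $\delta_h(z)$. By (ii), every insertion displaces the curve by $O(h^{s'+1})$. The linear effects on the endpoint cancel by \eqref{eq:cancel}. So the new curve ends at
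\[ \gamma(T)+O(h^{2s'+2}+h^{s+1})=\gamma(T)+O(h^{s+1}). \]
In step at most $s$ we have locally $\dist(x,x')\lesssim|x-x'|^{1/s}$, so this error is removed with length $o(h)$. We have shortened $\gamma$ by $ch-o(h)$, a contradiction.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:half} first in the manifold and then in free Carnot groups. For $\nu=\lfloor\log_2(2s/3)\rfloor$, every $\nu$ times iterated blowup is $\lfloor s/2^\nu\rfloor$-minimal, and $\lfloor s/2^\nu\rfloor\in\{1,2\}$. In sub-Riemannian Carnot groups of step at most $2$, all geodesics defined on $\R$ are lines \cite[Proposition 2.2]{Kis}.
\end{proof}

\section{On sharpness of Theorem~\ref{thm:half}}\label{sec:sharp}

The examples come from iterating one construction.

\begin{proposition}\label{prop:step}
There are absolute constants $p\le C_0$ with the following property. Suppose a model with control $\bar u$ has degrees at most $d$ and defects at most $D$, where $d\ge D\ge C_0$. Then there is a model with degrees at most $2(d+D)+1$ and defects at most $2D+1$ whose control is not constant and has, as a blowup at $0$, the image of $\bar u$ under an injective affine map.
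\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:examples} and of the lower bound in Theorem~\ref{thm:main}]
Start from the model with $V=\R$, no variables, no masses and $\bar u_0=1$. Applying the proposition repeatedly gives models with controls $\bar u_\nu$, defects at most $2^\nu(C_0+1)-1$ and degrees at most $(\nu+1)2^\nu(C_0+1)$. An injective affine image of the non-constant control $\bar u_1$ is a $\nu$ times iterated blowup of $\bar u_{\nu+1}$. Lemma~\ref{lem:model} now gives Theorem~\ref{thm:examples}. Hence $N(s)>\nu$ whenever $s\ge C\nu2^\nu$, which is the lower bound.
\end{proof}

To prove Proposition~\ref{prop:step}, we copy $\bar u$ at very sparse scales $r_j$. Between the copies lie intervals, called checkpoints, on which the old variables and masses have known values. By Lemma~\ref{lem:model}, a competitor that nearly takes these values gains almost nothing. We force it to take them by integrals $\int P^2dy$, where $y$ is a new coordinate whose decrease is expensive. The positions of the checkpoints and the required values are stored in a rigid tuple.

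\subsection{The scales and the checkpoints}
For a large parameter $A$ and $y\in(0,1]$ put
\[ \tau=1+\log(1/y),\qquad\phi=\frac{\log\tau}{\log A}. \]
Thus $\phi$ takes the value $x\ge0$ at $y_x=\exp(1-A^x)$. Let
\[ S(x)=c\,(\sin2\pi x+\cos2\pi x-1)_+^M,\qquad\int_0^1S=1. \]
This function is supported in $[0,\frac14]+\mathbb Z$. Define functions of $y$ by
\[ S_i=S(\phi-i/4),\qquad m=\int_0^yS_3,\qquad T_q=\int_0^ym^qS_2|\phi'|\quad(q\ge1), \]
and put $\bar\chi=b^2S_1$ and $\omega=b\bar\chi$. Multiples of $b$ are extended by zero to $\R$.

\begin{lemma}\label{lem:clock}
Let $\kappa=15^{-8}/30$. For every odd $M\ge5$ and all large $A$, every finite subset of the non-unital algebra generated by
\[ y^ib,\qquad y^ib\,(2y-1)_+^M,\qquad bS_1,\qquad bT_q\qquad(i\ge0,\ q\ge1) \]
lies in a $\kappa$-rigid tuple of $C^{M-2}$ functions supported in $[0,1]$.
\end{lemma}
\begin{proof}
Start from Lemma~\ref{lem:base} with $I$ large. Apply Lemma~\ref{lem:ops} eight times, adjoining:
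\begin{enumerate}[label=\arabic*.]
\item $b/y$, by (b) with $f_1=yb$;
\item $b\tau$, by (d) with $\theta=(1,\tau)$;
\item $b\phi'=-b/(y\tau\log A)$, by (b) with $f_1=b\tau$;
\item $b\cos2\pi l\phi$ and $b\sin2\pi l\phi$ for $l\le M$, by (d);
\item the $bS_i$ and the required $y^ib\,(2y-1)_+^M$, by (c);
\item $bS_2\phi'$, by (b) with $f_1=b$;
\item the required $bm^q$ and $bT_q$, by (d) with $\theta=(1,m,m^2,\dots,T_1,T_2,\dots)$;
\item the given elements of the algebra and the intermediate products, by (a).
\end{enumerate}
In steps 2 and 7 we can take $\Phi$ triangular, with unit diagonal and entries $O(\tau)$. In step 4 we take $\Phi$ orthogonal and tending pointwise to the identity as $A\to\infty$. So (d) applies. Each function from steps 1--7 has the form $b\theta$ with $\theta\in C^{M-1}((0,1])$ and $|\theta^{(i)}|\lesssim y^{-i-1}$. Hence it is $C^{M-2}$ on $\R$.
\end{proof}

Since $\kappa$ does not depend on $M$, we can fix integers in the following order:
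\begin{equation}\label{eq:constants}
k\ge20+1/\kappa,\quad p=8k,\quad n\ge12kp/\kappa,\quad M=6n+3,\quad C_0=12n+1.
\end{equation}
Fix also a model $(V,z,Y,\mu,\bar u)$ as in Proposition~\ref{prop:step}.

For $j\ge0$ the function $m$ has a constant value $r_j$ on $\{j\le\phi\le j+\frac34\}$. For large $A$ we have $y_{j+1}\le r_j\le y_{j+3/4}\sup S$. The \emph{checkpoints} are the intervals $K_j=[y_{j+1/2},y_{j+1/4}]$. The functions $\bar\chi$ and $\omega$ vanish outside their union, and
\begin{equation}\label{eq:T}
T_q=\sum_{i\ge j}r_i^q\quad\text{on }K_j.
\end{equation}
Fix $A$ so large that Lemma~\ref{lem:clock} holds, $A^{1/4}\ge18dM$, and
\begin{equation}\label{eq:separation}
y_{1/4}<\tfrac14,\qquad y_{j+5/4}<r_j^2/2,\qquad4r_j<y_{j+1/2}\qquad(j\ge0).
\end{equation}
On $I_j=[y_{j+7/16},y_{j+5/16}]\subset K_j$ we have $S_1\gtrsim1$, so $\omega\gtrsim y_{j+1/2}^{3M}$. Since $y_{j+1/2}\gtrsim r_j^{A^{-1/4}}$, it follows that
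\begin{equation}\label{eq:large}
|I_j|\gtrsim r_j^{1/(6d)},\qquad\omega\gtrsim r_j^{1/(6d)}\quad\text{on }I_j.
\end{equation}

\subsection{The new curve}
Let $U(t)=\bar u((t-r_j^2)/r_j)$ on the disjoint intervals $[r_j^2,r_j^2+r_j]$, and $U=Y$ elsewhere. This control leads to the state $z=0$, $\mu_\alpha=\bar\mu_\alpha\sum_jr_j^{q_\alpha}$. Let $g\in\F_d(V)$ be the signature of a control that steers this state back to $(z,\mu)=0$.

The signature map on $L^2([\frac12,1];V)$ takes the value $g$ at some regular point: append a regular control and its reverse to any control with signature $g$. The products of $b\,(2y-1)_+^M$ with $V$-valued polynomials are dense in this space. By the implicit function theorem, there is therefore a finite-dimensional space $\Psi$ of such products on which
\begin{equation}\label{eq:reset}
\psi\mapsto\text{the signature of }(Y+\psi)|_{[1/2,1]}
\end{equation}
takes the value $g$ at a regular point.

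Introduce a new scalar control $\dot y$, and write $dy=\dot y\,dt$. The function $y$ itself will not be a variable of the system. A \emph{register} $a$ of degree $j$ is a chain of variables $a=a^{(0)},\dots,a^{(j-1)}$ of degrees $j,\dots,1$. They satisfy $da^{(i)}=a^{(i+1)}dy$ for $i<j-1$, and the time derivative of $a^{(j-1)}$ is a further new control. We write $a'=a^{(1)}$. Each register is assigned a function $f(y)$, its \emph{profile}. Using Lemma~\ref{lem:clock}, we take the following registers.
\begin{itemize}
\item \emph{Coarse registers}, whose profiles form a $\kappa$-rigid tuple. They include $\zeta_j$, of degree $j$ and profile $b^j$, for $k\le j<2k$. The others have degree $k$.
\item Registers $\zeta_j$ of degree $j$ and profile $b^j$ for $2k\le j\le2n$. We write $\zeta=\eta_0=\zeta_{2n}$.
\item A register $\chi$ of degree $1$ and profile $\bar\chi$.
\item \emph{Fine registers}, whose profiles form another $\kappa$-rigid tuple. They include the following, for $1\le i\le2M$ and $2\le q\le p$:
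\[ \begin{array}{c|cccccc}
\text{register}&\rho&\eta_i&a_b&a_\omega&a_q&a_q^T\\\hline
\text{profile}&b^{2n}&y^ib^{2n}&b&\omega&\omega^q&\omega^qT_q\\
\text{degree}&2n+1&2n&2n&2n+1&2n&2n+q
\end{array} \]
The others have degree $2n$, and the span of their profiles contains the components of all $\psi\in\Psi$. Let $a_\psi$ denote a corresponding $V$-valued combination of them, linear in $\psi$.
\end{itemize}
Let $x$ be the vector of the last variables $a^{(j-1)}$ of all registers, and let $F$ be the vector of the corresponding derivatives $f^{(j-1)}$ of their profiles. For a large parameter $\Lambda$, give the new controls $(\dot y,\dot x,u)$ the squared norm
\[ \Lambda^2\dot y^2+|\dot x|^2+|u|^2. \]
Put $\varsigma=\sqrt{\Lambda^2+1}$. The new distinguished unit vector is $(1,0,Y)/\varsigma$. From now on, \emph{all implied constants are independent of $\Lambda$}.

The \emph{reference curve} is given by $y(0)=0$ and
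\[ \dot y=v(y),\quad x=F(y),\quad u=U(t)+\psi(y),\quad\text{where }v^2=\frac{\varsigma^2-|Y+\psi|^2}{\Lambda^2+|F'|^2}. \]
Along it each register equals its profile evaluated at $y$. For bounded $\psi$ we have $v=1+O(\Lambda^{-2})$. So by \eqref{eq:separation} the $j$th copy of $\bar u$ is traversed while $y$ lies strictly between $K_{j+1}$ and $K_j$. There $\psi=0$, so the speed is always $\varsigma$.

On $y\in[\frac12,1]$, with $y$ as parameter, the old system is driven by $(Y+\psi)/v$. This depends smoothly on $(\psi,\Lambda^{-2})$. By \eqref{eq:reset} and the implicit function theorem, we can choose $\psi\in\Psi$, bounded as $\Lambda\to\infty$, so that $(z,\mu)$ returns to $0$ at $y=1$.

The reference control is not constant, and it equals $(1,0,Y)$ when $y\notin[0,1]$. Since $r_{j-1}^2/r_j\to\infty$, its blowup at $0$ along the scales $r_j$ is $(1,0,\bar u)$. Dividing it by $\varsigma$ and dilating, we obtain the control of the new model. It has the blowup required in Proposition~\ref{prop:step}.

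\subsection{The new system}
The new variables include the $z_i$, the $\mu_\alpha$ and the registers. They also include
\[ Z_{ij}=\chi^jz_i,\qquad0\le j\le d_i-e_i, \]
with degree $d_i+j$ and order $e_i+j$. These orders are admissible. Indeed, $\dot Z_{ij}=jZ_{i,j-1}\dot\chi+\chi^j\ip{P_i(z)}u$. In a monomial of $P_i$ of order $e\ge e_i-1$, we can distribute $\min(j,d_i-1-e)$ factors $\chi$ among the variables. This produces a monomial of order $\min(e+j,d_i-1)\ge e_i+j-1$.

The remaining variables are of two kinds, both of which return to zero along the reference curve. If a homogeneous polynomial $P$ vanishes along that curve, we \emph{impose} $P=0$ by adding the variable $\int P^2dy$. Next, let $\Omega$ be linear in the controls, with homogeneous polynomial coefficients of degree $l$. We \emph{record} $\int\Omega\,dt$ by adding the variable
\[ \int\Omega\,dt-c\int\Pi\,dy. \]
Here $\Pi$ is a product of registers $\zeta_j$ of total degree $l$, and $c$ makes the final value zero on the reference curve. Its profile is $b^l$, so $c$ exists, and $c=O(1)$ in all cases below. Moments of registers are integrals with respect to $dy$.
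\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The moments of the coarse registers are masses of the new model.
\item\label{S2} The moments of the fine registers are recorded. Here $l\ge4n-2$, and we take for $\Pi$ a product of at least three $\zeta_j$ with $n\le j<2n$.
\item\label{S3} We record $\int\ip{a_\psi}{u-\dot yY}\,dt$. We also record $\int a^2dy$ whenever $a$ is a register, an old mass, or an old variable of order $0$. Here $\Pi$ is a product of at least two $\zeta_j$ with $k\le j<2k$. If $l<2k$, the integral is made a mass instead.
\item\label{S4} We impose $Z_{ij}=0$ whenever $e_i+j\ge1$, and give $\int Z_{ij}^2dy$ the order $2(e_i+j)+1$.
\item\label{S5} We impose the following homogeneous relations.
\end{enumerate}
\begin{gather}
\zeta_j=\zeta_{\lfloor j/2\rfloor}\zeta_{\lceil j/2\rceil}\quad(2k\le j\le2n),\label{eq:ladder}\\
\zeta\rho'=\zeta'\rho,\qquad\rho(\zeta\eta_1'-\zeta'\eta_1)=\zeta^3,\label{eq:scale1}\\
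\zeta\eta_{i+1}=\eta_1\eta_i\quad(i<2M),\qquad\zeta^2\zeta_{j+1}=\zeta_j\rho\sum_ic_i\eta_i\quad(n\le j<2n),\label{eq:scale2}\\
a_b\chi=a_\omega,\qquad a_{q_\alpha}\mu_\alpha=\bar\mu_\alpha a^T_{q_\alpha}.\label{eq:check}
\end{gather}
All variables that have not been given an order have order $0$.

The new masses have degree at most $8k=p$. The variables in \ref{S4} have degree at most $2(d+D)+1$ and defect at most $2D$. An old variable of order $0$ has degree at most $D$, so its record has degree at most $2D+1$. Apart from these and the $Z_{ij}$, all variables have degree at most $12n+1=C_0$. This proves the bounds in Proposition~\ref{prop:step}. Condition \ref{M1} holds by construction, since on the checkpoints $z=0$ and $\mu_\alpha=\bar\mu_\alpha T_{q_\alpha}$.

\subsection{Proof of minimality}
It remains to prove \ref{M2} for large $\Lambda$. Take a loop of the new system with the reference masses. Parametrize it with speed $\varsigma$, and extend it to all times by the control $(1,0,Y)$. Its excess, multiplied by $\varsigma$, is
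\[ \E=\int\big(\varsigma^2-\Lambda^2\dot y-\ip uY\big)dt=\frac12\int\big(\Lambda^2(\dot y-1)^2+|\dot x|^2+|u-Y|^2\big)dt. \]
The reference value $\bar\E$ is $O(1)$, and we may assume $\E\le\bar\E$. Then $\Bad=\{t:\dot y<\frac12\}$ has measure $O(\Lambda^{-2})$. Fix any $\ell$ with $|\Bad|<\ell\le|\Bad|+\Lambda^{-2}$. We shall prove
\begin{equation}\label{eq:goal}
\E\ge\bar\E+c\Lambda^2|\Bad|-C\Lambda\ell,
\end{equation}
with $c,C>0$ independent of $\Lambda$, $\ell$ and the loop. Letting $\ell\downarrow|\Bad|$ then gives \ref{M2} for large $\Lambda$. Note that $\Lambda\ell\lesssim\ell^{1/2}\lesssim1/\Lambda$, and that we are free to add a constant to $y$.

Since $|\dot y|\le2$, we have $1\le2\dot y+5\cdot1_\Bad$. So every nonzero compactly supported Lipschitz function $Z(t)$ satisfies
\begin{equation}\label{eq:peak}
\frac{\sup|Z|^3}{2\Lip Z}\le\int Z^2dt\le2\int Z^2dy+5\ell\sup Z^2.
\end{equation}
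The left inequality comes from integrating near a maximum point of $|Z|$.

\medskip\noindent\emph{Step 1: a priori bounds.}
Let $a$ be a register of degree $j$. As $\|\dot x\|_2\lesssim1$, Taylor's formula gives for $|t-t_0|\le1$
\begin{equation}\label{eq:taylor}
a^{(i)}(t)=\sum_{l<j-i}a^{(i+l)}(t_0)\frac{(y(t)-y(t_0))^l}{l!}+O(|t-t_0|^{j-i-1/2}).
\end{equation}
Suppose $\int a^2dy\lesssim1$, and let $\beta=\max_{i,t}|a^{(i)}(t)|$ be attained at $t_0$. On $[t_0,t_0+1]$ the function $y$ increases by at least $\frac14$. By \eqref{eq:taylor}, equivalence of norms on polynomials, and \eqref{eq:peak},
\[ \beta^2\lesssim1+\int a^2dt\lesssim1+\ell\beta^2. \]
So $\beta$ and $\int a^2dt$ are $O(1)$. This applies to the coarse registers by \ref{S1}. Consequently all integrals in \ref{S3} are $O(1)$, and it applies to all registers.

The $z_i$ and $\mu_\alpha$ are bounded in the same way, by induction on the degree. Indeed, once the variables of lower degree are bounded, such a variable changes by $O(1)$ in unit time. The $dy$-integral of its square is $O(1)$ by \ref{S3} or \ref{S4}.

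\medskip\noindent\emph{Step 2: registers are almost functions of $y$.}
Let $t(y)$ be the first time at which the level $y$ is reached. Let $\mathcal O$ be the open set of times at which $y$ is below its running maximum. On each of its components $\int\dot y\,dt=0$, so $|\mathcal O|\le5\ell$. Similarly $t-t(y(t))\le5\ell$ for all $t$.

Consider a time interval of length $h\le5\ell$ with the same value of $y$ at both ends. For registers of degree at least $j\ge3$, \eqref{eq:taylor} shows that on it $a$ and $a'$ differ by $O(h^{j-2})$ from polynomials in $y(t)$. Hence over this interval the increment of $a$ is $O(h^{j-2})$. So is $\int Q\,dy$, for any fixed monomial $Q$ in such $a$ and $a'$.

Sum over the components of $\mathcal O$. For a register of degree $j\ge3$, the distributional derivative of $a\circ t$ is then $a'\circ t+\vartheta$, where $\vartheta$ is a measure of total variation $O(\ell^{j-2})$. Put
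\[ \hat a=a\circ t-\vartheta*(e^{-y}1_{y>0}). \]
Then $\hat a$ is Lipschitz, and $(\hat a,\hat a')$ differs from $(a\circ t,a'\circ t)$ by $O(\ell^{j-2})$ in $L^1\cap L^\infty$. In particular $\hat a\in H^1$ and $|\hat a|,|\hat a'|\lesssim1$. For a non-constant monomial $Q$ as above,
\begin{equation}\label{eq:graph}
\int Q(a,a')\,dy=\int_\R Q(\hat a,\hat a')+O(\ell^{j-2}),
\end{equation}
where $j$ is the least degree of the registers involved. Also, with $f$ the profile of $a$,
\begin{equation}\label{eq:back}
\|a-f\circ y\|_*\lesssim\|\hat a-f\|_*+\ell^{j-2}.
\end{equation}
For the uniform part of \eqref{eq:back}, compare $t$ with $t(y(t))$. For the $L^2$ part, use the uniform bound on $\mathcal O\cup\Bad$ and change variables elsewhere.

By \eqref{eq:graph}, a relation imposed among registers of degree at least $j$ holds for the functions $\hat a$ up to $O(\ell^{(j-2)/2})$ in $L^2$. If it contains no derivatives, it holds uniformly up to $O(\ell^{(j-2)/3})$.

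\medskip\noindent\emph{Step 3: the coarse registers.}
By \ref{S1}, \eqref{eq:graph} and rigidity, after a translation of $y$ all coarse registers satisfy $\|\hat a-f\|_*\lesssim\ell^{\kappa(k-2)}\le\ell$. Hence the integrals in \ref{S3} differ by $O(\ell)$ from their reference values.

Put $\lambda=\ell^{1/(2k)}$. The $j$th relation in \eqref{eq:ladder} holds uniformly up to $O(\lambda^j)$. Induction on $j$ gives
\begin{equation}\label{eq:zeta}
|\hat\zeta_j-b^j|\lesssim\min\{\ell,\ \lambda(b+\lambda)^{j-1}\},\qquad k\le j\le2n.
\end{equation}

\medskip\noindent\emph{Step 4: the fine registers.}
On the interval $J=\{b\ge\lambda^{1/2}\}$ we have $\hat\zeta_j\ge b^j/2$ by \eqref{eq:zeta}. Put $\delta=\ell^{n/5}$. Since $\ell^{(n-2)/3}\lambda^{-3n}\le\delta$, on $J$ we may divide \eqref{eq:scale1} and \eqref{eq:scale2} by products of the $\hat\zeta_j$ of total degree at most $6n$, keeping errors $O(\delta)$.

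The first relation in \eqref{eq:scale1} gives $\hat\rho/\hat\zeta=r+O(\delta)$ on $J$ for a constant $r$. The second gives $(r+O(\delta))(\hat\eta_1/\hat\zeta)'=1$, up to $O(\delta)$ in $L^1(J)$. On $[\frac14,\frac34]$ these quotients and their derivatives are bounded, so $1\lesssim|r|\lesssim1$. Therefore $\hat\eta_1/\hat\zeta=(y-y_*)/r+O(\delta)$ on $J$, with $y_*=O(1)$. Now \eqref{eq:scale2} gives
\[ \hat\zeta_{j+1}/\hat\zeta_j=\tilde B+O(\delta)\quad(n\le j<2n),\qquad\tilde B(y):=rB\Big(\frac{y-y_*}r\Big). \]
By \eqref{eq:ladder}, $\hat\zeta_n=\hat\zeta_{2n}/\hat\zeta_n+O(\delta)=\tilde B^n+O(\delta)$. Thus $\hat\zeta_j=\tilde B^j+O(\delta)$ on $J$ for $n\le j\le2n$.

By \eqref{eq:zeta}, the polynomials $\tilde B$ and $B$ differ by $O(\ell)$ on $[\frac14,\frac34]$. Comparing their two leading coefficients gives $r=1+O(\ell)$ and $y_*=O(\ell)$. In particular $\tilde B>0$ on $J$. Outside $J$, both $\hat\zeta_j$ and $\tilde B_+^j$ are $O(\lambda^{j/2})$. Hence on all of $\R$
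\[ |\hat\zeta_j-\tilde B_+^j|\lesssim\ell^{n/(4k)},\qquad n\le j\le2n. \]

Subtract $y_*$ from $y$ and replace the loop by its $1/r$-dilate, transforming the functions $\hat a$ accordingly. The result is again a loop of speed $\varsigma$. Both $\E$ and $|\Bad|$ are multiplied by $1+O(\ell)$, so it suffices to prove \eqref{eq:goal} for the new loop. The bounds of Steps 1 and 2 and the $O(\ell)$ estimates of Step 3 persist, and $\tilde B_+$ becomes $b$.

For each product $\Pi$ in \ref{S2} we now have $\int\Pi\,dy=\int b^l+O(\ell^{n/(4k)})$. To see this outside $[0,1]$, bound two factors in $L^2$ and the others uniformly. So the moments of the fine registers are within $O(\ell^{n/(4k)})$ of their reference values. By rigidity and \eqref{eq:constants}, their functions $\hat a$ are within $O(\ell^{3p})$ of a common translate of the profiles. The translation is $O(\ell)$, since $\hat\rho=b^{2n}+O(\ell)$ near $y=\frac12$. After translating $y$ once more, we have
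\begin{equation}\label{eq:close}
\begin{aligned}
\sup|a-f\circ y|&\lesssim\ell&&\text{for all registers except }\chi,\\
\|a-f\circ y\|_*&\lesssim\ell^{3p}&&\text{for all fine registers.}
\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 5: the checkpoints.}
The function $a_b\chi-a_\omega$ has Lipschitz constant $O(\Lambda)$, and its vanishing was imposed. By \eqref{eq:peak} and \eqref{eq:close},
\begin{equation}\label{eq:chi}
|b(y)\chi-\omega(y)|=b(y)|\chi-\bar\chi(y)|\lesssim\Lambda\ell.
\end{equation}

Let $\beta$ be the maximum of $\sup|Z|^{1/e}$ over the variables $Z=Z_{ij}$ of positive order $e$. By Step 1 and the definition of order, $\Lip Z\lesssim\Lambda\beta^{e-1}$. Apply \eqref{eq:peak} and \ref{S4} to a maximizing $Z$. We get $\beta\lesssim\Lambda\ell$, and then $\int Z^2dt\lesssim\ell(\Lambda\ell)^{2e}$ for all these variables. Taking $j=d_i-e_i$, we obtain
\begin{equation}\label{eq:z}
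|\chi|\,\|z\|\lesssim\Lambda\ell,\qquad\int\chi^{2d_i}z_i^2\,dt\lesssim\ell(\Lambda\ell)^{2d_i}.
\end{equation}
By \eqref{eq:chi}, also $\omega(y)\|z\|\lesssim\Lambda\ell$.

Next fix $\alpha$, and put $q=q_\alpha$, $\xi_\alpha=\mu_\alpha-\bar\mu_\alpha T_q(y)$ and $Z=\omega(y)^q\xi_\alpha$. Now let $\beta=\sup|Z|^{1/q}$. We have $\omega T_q'=0$, $|\xi_\alpha|\lesssim1$ and $|\dot\mu_\alpha|\lesssim\Lambda\|z\|^{q-1}$. Therefore
\[ \Lip Z\lesssim\Lambda(\beta+\Lambda\ell)^{q-1}. \]
By \eqref{eq:check} and \eqref{eq:close}, $|\int Z^2dy|\lesssim\ell^{3p}\le\ell^{2q+1}$. If $\beta\ge\Lambda\ell$, then \eqref{eq:peak} gives $\beta^{2q+1}\lesssim\Lambda\ell\beta^{2q}$. So in any case $\beta\lesssim\Lambda\ell$, and
\begin{equation}\label{eq:mu}
\int\omega(y)^{2q}\xi_\alpha^2\,dt\lesssim\ell(\Lambda\ell)^{2q}.
\end{equation}

Let $j_*$ be the largest index with $r_{j_*}\ge\ell$, and let $j\le j_*$. When $y\in I_j$, we have $\omega\gtrsim\ell^{1/(6d)}$ by \eqref{eq:large}, so $\omega\lesssim|\chi|$ by \eqref{eq:chi}. Average \eqref{eq:z} and \eqref{eq:mu} over the first hitting times of the points of $I_j$. This yields one such time $t_j$ at which each $\xi\in\{z_i,\xi_\alpha\}$, of degree $q\in\{d_i,q_\alpha\}$ respectively, satisfies
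\[ |\xi(t_j)|^{1/q}\lesssim\Lambda\ell\,r_j^{-1/(6d)}\big(\ell\,r_j^{-1/(6d)}\big)^{1/(2q)}\le\Lambda\ell\,r_j^{1/(4d)}=:\eps_j. \]
Here we used $1\le q\le d$ and $\ell\le r_j$. Let $t_{j_*+1}<t_{j_*}$ be a time before the loop starts, and put $\eps_{j_*+1}=\ell$. By \eqref{eq:T} and $\sum_{j>j_*}r_j\lesssim\ell$, for $0\le j\le j_*+1$ we have
\[ \|z(t_j)\|\lesssim\eps_j,\qquad\Big|\mu_\alpha(t_j)-\bar\mu_\alpha\sum_{i\ge j}r_i^{q_\alpha}\Big|\lesssim\eps_j^{q_\alpha}. \]
The times $t_j$ decrease with $j$, and $\sum\eps_j\lesssim\Lambda\ell$. Applying Lemma~\ref{lem:model} for the old model on each $[t_{j+1},t_j]$, we get
\begin{equation}\label{eq:old}
\ex(u|_{(-\infty,t_0]})\ge\ex(\bar u)\sum_{j\ge0}r_j-C\Lambda\ell.
\end{equation}

\medskip\noindent\emph{Step 6: comparison of lengths.}
Compare the velocity $w=(\dot y,\dot x,u)$ with $w^*=(v(y),v(y)F'(y),u^*)$. For $t\le t_0$, let $u^*$ be a unit vector with $\ip{u^*}u=|u|$. For $t>t_0$, let $u^*=Y+\psi(y)$. Since $\psi(y)=0$ for $t\le t_0$, both $w$ and $w^*$ have norm $\varsigma$. Therefore
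\begin{align*}
\E=\frac12\int|w-w^*|^2dt&+\Lambda^2\int(v-1)\,dy+\int vF'\cdot dx\\
&+\int\ip{\psi(y)}u\,dt+\ex(u|_{(-\infty,t_0]}).
\end{align*}
The same identity holds for the reference curve, with $t_0$ a time at which $y\in K_0$. There the first term is zero and the last is $\ex(\bar u)\sum r_j$. We compare the five terms.

The first is at least $\Lambda^2|\Bad|/32$, because $v\ge\frac34$. The second does not depend on the curve.

In the third, a register of degree $j$ contributes $(-1)^j\int(vf^{(j)})^{(j)}a\,dy$, after $j$ integrations by parts. The coefficient is bounded and supported in $[0,1]$, since all registers have degree at most $3n$ and all profiles are $C^{6n}$. The curve spends time $O(1)$ in $\{0\le y\le1\}$. So by \eqref{eq:close} the contribution is within $O(\ell)$ of the reference value, except for $\chi$. For $\chi$ it is within $O(\Lambda\ell)$, by \eqref{eq:chi} and $|(v\bar\chi')'|\lesssim b$.

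By \eqref{eq:close} and $\|u-\dot yY\|_2\lesssim1$, the fourth term equals
\[ \int\ip{a_\psi}{u-\dot yY}\,dt+\int\ip{\psi(y)}Y\,dy+O(\ell). \]
By Step 3 this is within $O(\ell)$ of the reference value. The fifth term is bounded below by \eqref{eq:old}. Adding up gives \eqref{eq:goal}, which completes the proof of Proposition~\ref{prop:step}.\qed

\begin{thebibliography}{MPV18b}
\bibitem[CLN26a]{CLNa} N. Cavallucci, E. Le Donne, and S. Nicolussi Golo, \emph{Carnot geodesics with H\"older controls}, arXiv:2610.38481.
\bibitem[CLN26b]{CLNb} N. Cavallucci, E. Le Donne, and S. Nicolussi Golo, \emph{Carnot geodesics with arbitrarily small H\"older exponents}, arXiv:2612.24841.
\bibitem[CJM$^+$25]{CJM} Y. Chitour, F. Jean, R. Monti, L. Rifford, L. Sacchelli, M. Sigalotti, and A. Socionovo, \emph{Not all sub-Riemannian minimizing geodesics are smooth}, arXiv:2501.18920.
\bibitem[CG90]{CG} L. Corwin and F. P. Greenleaf, \emph{Representations of nilpotent Lie groups and their applications, Part I}, Cambridge University Press, 1990.
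\bibitem[Hak20]{Hak} E. Hakavuori, \emph{ODE trajectories as abnormal curves in Carnot groups}, arXiv:2006.09783.
\bibitem[HL16]{HL16} E. Hakavuori and E. Le Donne, \emph{Non-minimality of corners in subriemannian geometry}, Invent. Math. \textbf{206} (2016).
\bibitem[HL23]{HL23} E. Hakavuori and E. Le Donne, \emph{Blowups and blowdowns of geodesics in Carnot groups}, J. Differential Geom. \textbf{123} (2023), arXiv:1806.09375.
\bibitem[Kis03]{Kis} I. Kishimoto, \emph{Geodesics and isometries of Carnot groups}, J. Math. Kyoto Univ. \textbf{43} (2003).
\bibitem[LL26]{LL} E. Le Donne and L. Lokutsievskiy, \emph{Besov regularity of sub-Riemannian geodesics}, arXiv:2612.40026.
\bibitem[LM08]{LM} G. P. Leonardi and R. Monti, \emph{End-point equations and regularity of sub-Riemannian geodesics}, Geom. Funct. Anal. \textbf{18} (2008).
\bibitem[LS95]{LS} W. Liu and H. J. Sussmann, \emph{Shortest paths for sub-Riemannian metrics on rank-two distributions}, Mem. Amer. Math. Soc. \textbf{118} (1995).
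\bibitem[MPV18a]{MPVa} R. Monti, A. Pigati, and D. Vittone, \emph{Existence of tangent lines to Carnot--Carath\'eodory geodesics}, Calc. Var. Partial Differential Equations \textbf{57} (2018).
\bibitem[MPV18b]{MPVb} R. Monti, A. Pigati, and D. Vittone, \emph{On tangent cones to length minimizers in Carnot--Carath\'eodory spaces}, SIAM J. Control Optim. \textbf{56} (2018).
\bibitem[RSS26]{RSS} T. Rossi, A. J. A. Schiavoni Piazza, and A. Socionovo, \emph{Interior singularity and branching of geodesics in real-analytic sub-Riemannian manifolds}, arXiv:2603.23068.
\bibitem[WZ26]{WZ} Wang and Zelenko, \emph{A length-minimizing curve with discontinuous velocity in a smooth sub-Riemannian structure}, preprint, Hexagon:2611.00907v1, 2026.
\end{thebibliography}
\end{document}
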